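\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\bS}{\mathbf S}

\title[Sharp estimates for averages over ellipses]{Sharp $L^p$ improving and local smoothing estimates for averages over ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find, up to the boundary, all $(p,q)$ for which the elliptic maximal function is bounded from $L^p$ to $L^q$. We also prove local smoothing estimates of optimal order, for every $2\le p<\infty$, for the two- and three-parameter averages over ellipses. These follow from a sharp Sobolev estimate for cinematic families of plane curves with any number of parameters.
\end{abstract}

\maketitle

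\section{Introduction}

Write $\sigma$ for normalized arc length on $\mathbb S^1$ and $R_\theta$ for rotation through the angle $\theta\in\mathbb T$. Given $t,s>0$, let $\sigma^\theta_{t,s}$ be the image of $\sigma$ under $y\mapsto R_\theta(ty_1,sy_2)$. The elliptic maximal function is
\[
\mathfrak Mf(x)=\sup_{\theta\in\mathbb T,\ t,s\in[1,2]}|f*\sigma^\theta_{t,s}(x)|.
\]
Restricting to $t=s$ gives the local circular maximal function, which is bounded on $L^p$ for $p>2$ by Bourgain's theorem \cite{B}. Let $\Delta_d$ be the closed triangle with vertices
\[
(0,0),\qquad \Big(\frac1d,\frac1d\Big),\qquad Q_d=\Big(\frac2{2d+1},\frac1{2d+1}\Big).
\]
Schlag \cite{S} proved that the circular operator maps $L^p$ to $L^q$ when $(1/p,1/q)$ is interior to $\Delta_2$; see also \cite{SS,L}. For ellipses, Erdo\u gan \cite{E} showed that $L^p$ boundedness fails if $p\le4$. Lee, Lee, and Oh \cite{LLO} proved it for $p>12$, and Zahl \cite{Z} reached the optimal range $p>4$. It was noted in \cite{LLO} that $\mathfrak M$ is $L^p$ improving, but the range was not determined. Our first result does this.

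\begin{thm}\label{t:max3}
The estimate $\|\mathfrak Mf\|_q\le C\|f\|_p$ holds if $(1/p,1/q)$ is interior to $\Delta_4$, that is, if $p<q<2p$ and $5/p<1+1/q$. It fails if $(1/p,1/q)\notin\Delta_4$.
\end{thm}

The two-parameter operator
\[
\mathcal Mf(x)=\sup_{t,s\in[1,2]}|f*\sigma^0_{t,s}(x)|
\]
is bounded on $L^p$ for $p>4$ by \cite{LLO}. Chen, Guo, and Yang \cite{CGY} obtained the optimal range $p>3$ using \cite{PYZ}.

\begin{thm}\label{t:max2}
The estimate $\|\mathcal Mf\|_q\le C\|f\|_p$ holds if $(1/p,1/q)$ is interior to $\Delta_3$. It fails if $(1/p,1/q)\notin\Delta_3$.
\end{thm}

We do not decide what happens on the two off-diagonal sides of these triangles.

\subsubsection*{Multi-parameter local smoothing}
The main estimates of \cite{LLO} say that the two-parameter averages gain almost $3/p$ derivatives for $p\ge12$, and that the three-parameter averages gain almost $4/p$ derivatives for $p\ge20$, away from $t=s$. Finding the optimal ranges was left as a problem. We determine the order of smoothing for all $p\ge2$. Let $\mathbb D=B(0,2)\times[1/2,4]^2$ and
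\[
\beta_2(p)=\min\Big\{\frac12,\ \frac14+\frac1p,\ \frac3p\Big\},\qquad
\beta_3(p)=\min\Big\{\frac12,\ \frac13+\frac2{3p},\ \frac14+\frac5{4p},\ \frac4p\Big\}.
\]

\begin{thm}\label{t:ls}
Let $2\le p<\infty$. Then
\begin{align}
\|f*\sigma^0_{t,s}(x)\|_{L^p(\mathbb D)}&\le C\|f\|_{L^p_{-\beta}}&&\text{if }\beta<\beta_2(p),\label{ls2}\\
\big\||t-s|^{1/p}f*\sigma^\theta_{t,s}(x)\big\|_{L^p(\mathbb D\times\mathbb T)}&\le C\|f\|_{L^p_{-\beta}}&&\text{if }\beta<\beta_3(p).\label{ls3}
\end{align}
The estimates fail if $\beta>\beta_2(p)$ and $\beta>\beta_3(p)$, respectively.
\end{thm}

Thus the ranges $p\ge12$ and $p\ge20$ become $p\ge8$ and $p\ge11$, and these are best possible. The same holds for the half-wave operators in terms of which \cite[Theorem 1.3]{LLO} is stated; see Section \ref{s:rem}.

Theorem \ref{t:ls} comes from a general result. Denote points of the plane by $(v,y)$. For a smooth real function $h$ on an open subset of $\R^n\times\R$ and a smooth amplitude $a$ compactly supported there, put
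\[
Tf(z)=\int f(v,h(z,v))\,a(z,v)\,dv.
\]
We use the multi-parameter cinematic curvature condition of \cite{Z,CGY}:
\[
(\mathrm C_d)\qquad \nabla_zh,\ \partial_v\nabla_zh,\ \dots,\ \partial_v^d\nabla_zh\quad\text{are linearly independent.}
\]
Set $p_d=d(d+1)/2+1$ and
\[
\beta(d;p,q)=\min\Big\{\frac{d+1}q-\frac1p,\ \min_{1\le j\le d}\Big(\frac1j+\frac{j+1}{2q}-\frac{j+1}{jp}\Big)\Big\}.
\]

\begin{thm}\label{t:gen}
Let $d\ge1$ and suppose that $(\mathrm C_d)$ holds on the support of $a$. If $1<p\le q<\infty$ and $\beta<\beta(d;p,q)$, then $T$ maps $L^p_{-\beta}(\R^2)$ to $L^q(\R^n)$. If $n=d+1$ and $a\not\equiv0$, this fails for $\beta>\beta(d;p,q)$.
\end{thm}

In particular, $T$ gains almost $d/p$ derivatives on $L^p$ for $p\ge p_d$. This order was obtained for large $p$ in \cite{CGY}. The case $d=2$ is the local smoothing theorem of Guth, Wang, and Zhang \cite{GWZ}, in the variable coefficient form of \cite{GLMX}. Sharp smoothing estimates for other families were proved in \cite{GMO} (dilates of a curve in $\R^n$) and \cite{Sc} (multi-parameter averages related to quadratic manifolds). For constant coefficient estimates for cones over moment curves, see \cite{GM,JO}.

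\subsubsection*{Key observations}
Zahl's Kakeya-type theorem can be applied to the ellipses in two ways. One may take a further supremum over one coordinate of the center, or one may freeze a coordinate. Both devices occur in \cite{Z,CGY}. We observe that the two resulting mixed norm estimates interpolate exactly to the vertex $Q_d$.

For local smoothing, decoupling $Tf$ directly requires $p\ge d(d+1)$. We first apply the Guth--Maldague square function estimate, over a short range of scales on which the variable coefficients are invisible. We then expand the square function into bilinear terms and decouple these, with weights, in one dimension less. Random signs bring us back to the original operator on shorter arcs. Terms whose frequency is too low for decoupling are handled by induction on $d$. The use of a radially thin cone, followed by a frequency analysis of the square function, comes from \cite{GWZ}; see also \cite{M,GM}. The weighted inequality is a form of refined decoupling \cite{GIOW,CLPY}.

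\smallskip
\noindent\textbf{Organization.}
Section \ref{s:max} proves Theorems \ref{t:max3} and \ref{t:max2}. Section \ref{s:var} contains the variable coefficient inequalities, from which Theorems \ref{t:gen} and \ref{t:ls} are derived in Section \ref{s:ls}.

\smallskip
\noindent\textbf{Notation.}
The frequency $\lambda$ is a large power of $2$, and $P_\lambda$ is a Littlewood--Paley projection to $|\xi|\sim\lambda$. We write $X\lessapprox Y$ if $X\le C_\epsilon\lambda^\epsilon Y$ for every $\epsilon>0$, and $O(\lambda^{-\infty})$ for terms that decay faster than every power of $\lambda$. The variable dual to $y$ is $\eta$.

\section{Proof of the maximal bounds}\label{s:max}

Condition $(\mathrm C_d)$ says that linear combinations of the functions $\partial_{z_i}h(z,\cdot)$ realize every $d$-jet at $v$. These functions are the first order displacements of the curve. The condition is unchanged if we multiply them by a nonvanishing factor, reparametrize the curve, or apply an affine map of the plane.

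For $z$ in a compact box $Z$, a compact interval $V$, and $0<\delta\le1$, put
\[
T^\delta f(z)=\frac1\delta\int_V\int_{-\delta}^\delta|f(v,h(z,v)+y)|\,dy\,dv.
\]
The following is the case $s=m-1$ of the main theorem of \cite{Z}.

\begin{thm}[Zahl]\label{t:zahl}
Let $m\ge2$ and $Z\subset\R^m$, and suppose that $(\mathrm C_{m-1})$ holds near $Z\times V$. Then, for every $\epsilon>0$,
\[
\Big\|\sup_{z_2,\dots,z_m}T^\delta f\Big\|_{L^m(dz_1)}\le C_\epsilon\delta^{-\epsilon}\|f\|_m.
\]
\end{thm}

\begin{lem}\label{l:mixed}
Let $d\ge2$ and $z=(z_1,z_2,z')\in Z\subset\R^{d+1}$. Suppose that, near $Z\times V$, the family satisfies $(\mathrm C_d)$ and each subfamily with $z_1$ fixed satisfies $(\mathrm C_{d-1})$. Suppose also that $z_1$ acts on the curves by horizontal or vertical translation. Then
\[
\Big\|\sup_{z'}T^\delta f\Big\|_{L^{2d+1}(dz_1dz_2)}^{2d+1}\le C_\epsilon\delta^{-\epsilon}\|f\|_{d+1}^{d+1}\|f\|_d^d.
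\]
\end{lem}

\begin{proof}
With $g=\sup_{z'}T^\delta f$ we have
\[
\iint g^{2d+1}\,dz_1dz_2\le\Big(\int\sup_{z_2}g^{d+1}\,dz_1\Big)\Big(\sup_{z_1}\int g^d\,dz_2\Big).
\]
Apply Theorem \ref{t:zahl} with $m=d+1$ to the first factor and with $m=d$ to the second. The latter bound is uniform in $z_1$: after subdividing $Z$, all the subfamilies are translates of arcs of a single family.
\end{proof}

Let $(M,d)$ be $(\mathfrak M,4)$ or $(\mathcal M,3)$. For each $d<r<\infty$ there is $c>0$ such that
\begin{equation}\label{decay}
\|MP_\lambda f\|_r\lesssim\lambda^{-c}\|f\|_r.
\end{equation}
For large $r$ this is proved in \cite[Section 2]{LLO}. The other cases follow by interpolation with the $L^r$ bounds recalled in the introduction. We shall prove
\begin{equation}\label{vertex}
\|MP_\lambda f\|_{2d+1}^{2d+1}\lessapprox|E|^2\qquad\text{whenever }|f|\le\mathbf 1_E.
\end{equation}
Every interior point $(1/p,1/q)$ of $\Delta_d$ lies strictly between $Q_d$ and a point $(1/r,1/r)$ with $d<r<\infty$. So \eqref{decay}, \eqref{vertex}, and H\"older's inequality give $\|MP_\lambda f\|_q\lesssim\lambda^{-c'}|E|^{1/p}$ with $c'>0$. Low frequencies are harmless. Summing in $\lambda$ gives restricted type bounds throughout the interior of $\Delta_d$, and the Marcinkiewicz theorem gives the strong type bounds since $p<q$.

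Put $\delta=1/\lambda$. The kernel of $P_\lambda$ is dominated by a rapidly convergent sum of normalized indicator functions of $\delta$-squares, and $M$ is local and commutes with translations. Hence, for \eqref{vertex}, it suffices to bound the supremum of $T^\delta\mathbf 1_E$ over arcs of the ellipses that are graphs. We may assume that $E$ and $x$ lie in a fixed ball.

\subsection{The three-parameter operator}
The measure $\sigma^\theta_{t,s}$ is the image of $\sigma$ under the positive definite matrix $\bS=R_\theta\operatorname{diag}(t,s)R_\theta^{-1}$. We parametrize the ellipses $x+\bS\,\mathbb S^1$ by $z=(x,\bS)\in\R^5$.

\begin{lem}\label{l:ell}
This family satisfies $(\mathrm C_4)$. The subfamily with centers on a given line satisfies $(\mathrm C_3)$ at points off that line. The subfamily with a given center satisfies $(\mathrm C_2)$.
\end{lem}

\begin{proof}
By affine invariance we may work at the unit circle. A variation $(\dot x,\dot\bS)$ displaces $e=(\cos u,\sin u)$ in the normal direction by $\dot x\cdot e+e\cdot\dot\bS e$. These functions are the trigonometric polynomials of degree at most two. Those vanishing to order four at $u_0$ are the multiples of $(1-\cos(u-u_0))^2$, which does not vanish to order five. This proves $(\mathrm C_4)$. The first harmonic of this function is $-2\cos(u-u_0)$, so the corresponding $\dot x$ is parallel to $(\cos u_0,\sin u_0)$. This proves the second claim. For the third, the functions $1,\cos2u,\sin2u$ realize every $2$-jet.
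\end{proof}

After a finite decomposition and a rotation, we need only consider short arcs near the top points of the ellipses. Such an arc misses the horizontal line through the center. Lemma \ref{l:mixed} therefore applies with $d=4$ and $(z_1,z_2,z')=(x_2,x_1,\bS)$. This proves \eqref{vertex} for $\mathfrak M$.

\subsection{The two-parameter operator}\label{s:two}
Here the curvature condition fails at the vertices of the ellipse, and we use an exact scaling. By symmetry it is enough to consider the lower arc, which is the graph of
\begin{equation}\label{hdef}
h(z,v)=A+B\varphi_\kappa(v-x_1),\qquad \varphi_\kappa(w)=\frac{w^2}{1+\sqrt{1-\kappa w^2}},
\end{equation}
over $\kappa(v-x_1)^2\le3/4$. Here
\[
z=(x_1,A,B,\kappa),\qquad A=x_2-s,\quad B=s/t^2,\quad \kappa=t^{-2}.
\]
The family \eqref{hdef} is smooth across $\kappa=0$.

\begin{lem}\label{l:axis}
Let $w=v-x_1$. Wherever $B>0$, $w\ne0$, and $\kappa w^2<1$, the family \eqref{hdef} satisfies $(\mathrm C_3)$, and the subfamily with $x_1$ fixed satisfies $(\mathrm C_2)$.
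\end{lem}

\begin{proof}
Put $\varphi=\varphi_\kappa(w)$ and $\varrho=\sqrt{1-\kappa w^2}=1-\kappa\varphi$. Differentiating $w^2=2\varphi-\kappa\varphi^2$ gives $\varrho\nabla_zh=(-Bw,\varrho,\varrho\varphi,B\varphi^2/2)$. The last three entries span the same space as $1,\varphi,\varphi^2$. For $w\neq0$ we may use $\varphi$ as the coordinate, and $d^3w/d\varphi^3=3\varrho/w^5\ne0$.
\end{proof}

Since $\varphi_\kappa(\rho w)=\rho^2\varphi_{\rho^2\kappa}(w)$, we have
\begin{equation}\label{scale}
h(z,\rho v)=\rho^2h(\tilde z,v),\qquad \tilde z=(\tilde x_1,\tilde A,B,\tilde\kappa)=(x_1/\rho,A/\rho^2,B,\rho^2\kappa).
\end{equation}
Split the arc dyadically into the parts $|w|\sim\rho$, $\delta^{1/2}\le\rho\lesssim1$, and the part $|w|\lesssim\delta^{1/2}$. The last part is pointwise $O(\min\{\delta^{1/2},|E|/\delta\})=O(|E|^{2/7})$. The parts with $\rho$ larger than a small constant $\rho_0$ are covered by Lemmas \ref{l:mixed} and \ref{l:axis}, with $(z_1,z_2)=(x_1,x_2)$.

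Let $\rho\le\rho_0$ and $\tilde E=\{(v,y):(\rho v,\rho^2y)\in E\}$, so that $|\tilde E|=\rho^{-3}|E|$. By \eqref{scale}, the part $|w|\sim\rho$ is bounded by $\rho\,T^{\delta/\rho^2}\mathbf 1_{\tilde E}(\tilde z)$, where the average is over $|v-\tilde x_1|\sim1$. Each rescaled arc meets $O(1)$ unit squares $Q$, so we may treat the sets $\tilde E\cap Q$ separately and sum the seventh powers. Translating $Q$ to the origin, we have $|\tilde x_1|,|\tilde A|\lesssim1$, and hence $x_2=s+\rho^2\tilde A\sim1$. Set
\[
z_1=\tilde x_1,\qquad z_2=\frac{\rho^2}{x_2}=\frac{\tilde\kappa}{B+\tilde\kappa\tilde A}.
\]
Near $\tilde\kappa=0$, the functions $z_1,z_2,\tilde A,B$ are smooth coordinates on the family \eqref{hdef}, and they do not depend on $\rho$. Fixing $x$ fixes $(z_1,z_2)$, and $dx\sim\rho^{-1}dz_1dz_2$. By Lemmas \ref{l:mixed} and \ref{l:axis}, the contribution of this part to the left side of \eqref{vertex} is
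\[
\lessapprox\rho^7\rho^{-1}\sum_Q|\tilde E\cap Q|^2\le|E|^2.
\]
There are $O(\log\lambda)$ values of $\rho$, so \eqref{vertex} holds for $\mathcal M$.

\subsection{Necessary conditions}
Translation invariance forces $q\ge p$. If $f$ is the indicator of the $\delta$-neighborhood of an ellipse with $t,s\in(1,2)$, then $Mf\gtrsim1$ on a disc of radius $\sim\delta$. This forces $q\le2p$.

Next, take an ellipse $z_0$ with $t,s\in(1,2)$ and a point $(v_0,h(z_0,v_0))$ on it which is not a vertex. There the subfamily with fixed center satisfies $(\mathrm C_{d-2})$. For $d=4$ this is Lemma \ref{l:ell}; for $d=3$ the normal displacements are spanned by $1$ and $\cos2u$. So for each $x$ near the center of $z_0$ there is an ellipse $z(x)$, centered at $x$ and depending smoothly on $x$, with the same $(d-2)$-jet at $v_0$ as $z_0$. On a set of $x$ of measure $\gtrsim\rho$, the derivatives of order $d-1$ at $v_0$ differ by at most $\rho$. Testing with the indicator of
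\[
\{|v-v_0|\le\rho,\ |y-h(z_0,v)|\le C\rho^d\}
\]
gives $\rho^{1+1/q}\lesssim\rho^{(d+1)/p}$. Thus $(d+1)/p\le1+1/q$. These three conditions define $\Delta_d$, and Theorems \ref{t:max3} and \ref{t:max2} are proved.

\section{Variable coefficient inequalities}\label{s:var}

We use two constant coefficient results. In both, $I$ runs over the dyadic subintervals of $[0,1]$ of length $\nu$, the $F_I$ are Schwartz functions, and $\epsilon>0$. The first is due to C\'ordoba and Fefferman for $d=2$, to Maldague \cite{M} for $d=3$, and to Guth and Maldague \cite[Theorem 1]{GM} in general.

\begin{thm}\label{t:sq}
If each $\widehat{F_I}$ is supported within $O(\nu^d)$ of the arc $\{(s,\dots,s^d):s\in I\}\subset\R^d$, then
\[
\Big\|\sum_IF_I\Big\|_{p_d}\lesssim_\epsilon\nu^{-\epsilon}\Big\|\Big(\sum_I|F_I|^2\Big)^{1/2}\Big\|_{p_d}.
\]
\end{thm}

The second is the decoupling theorem of Bourgain, Demeter, and Guth \cite{BDG} in its usual cylindrical form. One passes to this form by locally projecting the curve to $\R^m$ and freezing the other variables.

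\begin{thm}\label{t:dec}
Let $\Upsilon:[0,1]\to\R^n$ be smooth, with $\Upsilon',\dots,\Upsilon^{(m)}$ linearly independent. If each $\widehat{F_I}$ is supported within $O(\nu^m)$ of $\Upsilon(I)$ and $2\le r\le m(m+1)$, then
\[
\Big\|\sum_IF_I\Big\|_r\lesssim_\epsilon\nu^{-\epsilon}\Big(\sum_I\|F_I\|_r^2\Big)^{1/2}.
\]
The constant is uniform over compact families of such curves.
\end{thm}

\subsection{Setting}
Fix $d\ge2$ and put
\[
p=p_d,\qquad u=p/2,\qquad r=p-2.
\]
Then $r/2+1=u$ and $2\le u\le r\le d(d-1)$.

Let $Z\subset\R^{d+1}$ be a ball and $V$ a dyadic interval, and suppose that $(\mathrm C_d)$ holds near $\overline Z\times \overline V$. We take them so small that, uniformly in $v_0\in V$, the map
\[
z\mapsto\zeta=\big(\partial_v^jh(z,v_0)\big)_{0\le j\le d}
\]
is a bi-Lipschitz diffeomorphism near $\overline Z$. With $\gamma(s)=(1,s,\dots,s^d/d!)$, Taylor's formula gives
\begin{equation}\label{taylor}
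h(z,v)=\zeta\cdot\gamma(v-v_0)+\mathcal E(\zeta,v),\qquad|\partial_\zeta^\alpha\partial_v^j\mathcal E|\lesssim_\alpha|v-v_0|^{d+1-j}
\end{equation}
for $j\le d+1$. Let $\chi$ be positive on $Z$ and zero elsewhere, with all its positive powers smooth. We write $L^p(\chi)$ for $L^p(\chi\,dz)$.

Fix an integer $N\ge d$, on which implicit constants may depend. Let $k\sim\lambda^{1/N^2}$ be a power of $2$, and set
\[
R=k^d,\qquad K=k^N.
\]
Let $\Omega\subset\{\eta\sim\lambda\}$ be a dyadic interval of length $\lambda K^{-2d}$, and fix $\eta_0\in\Omega$. We consider functions
\[
f(v,y)=\int_\Omega e^{i\eta y}\hat f(v,\eta)\,d\eta,\qquad v\in V,
\]
with the norm $\|f\|=\|f\|_2+\|f\|_p$. For dyadic intervals $J\subset V$ put
\[
T_Jf(z)=\int_Jf(v,h(z,v))\,dv,
\]
and for dyadic $L$ define
\[
\A(L)=\lambda^{-d}+\sup_{\|f\|\le1}\sum_{|\tau|=L}\|T_\tau f\|_{L^p(\chi)}^p.
\]
All sums over intervals are over dyadic intervals. From now on $\|f\|\le1$. Then $\iint|\hat f|\lesssim\lambda^{1/2}$, so $\A(L)$ is finite. We call $L$ \emph{admissible} if
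\[
L\le K^{-3d}\quad\text{and}\quad\lambda L^d\ge K^{4d}.
\]

We need the following consequence of integration by parts.

\smallskip
\noindent$(*)$ \emph{Let $c>0$ and $1\le\Lambda\lesssim\lambda$. Let $\phi(\zeta)$ be real, with all derivatives of positive order $O(\Lambda)$. Then $\chi^ce^{i\phi}$, as a function of $\zeta$, differs from a function with spectrum in $B(0,k\Lambda)$ by a function whose Schwartz seminorms are $O(\lambda^{-\infty})$.}
\smallskip

Such errors remain $O(\lambda^{-\infty})$ after integration against one or two copies of $\hat f$.

\subsection{A square function estimate}

\begin{lem}\label{l:sq}
If $|\tau|=L$ is admissible, then
\[
\|T_\tau f\|_{L^p(\chi)}^p\lessapprox\Big\|\sum_{I\subset\tau,\ |I|=L/K^2}|T_If|^2\Big\|_{L^u(\chi)}^u+O(\lambda^{-\infty}).
\]
\end{lem}

\begin{proof}
Use the coordinates $\zeta$ attached to the left endpoint $v_0$ of $\tau$. Apply $(*)$ to $\phi=\eta\mathcal E(\zeta,v)$ with $\Lambda=1+\lambda L^{d+1}$. Up to a negligible error, $\chi^{1/p}T_If$ has spectrum within $k\Lambda$ of $\{\eta\gamma(v-v_0):\eta\in\Omega,\ v\in I\}$. Divide the frequency coordinate $\xi_j$ by $\eta_0L^j$ for $0\le j\le d$. The spectrum then lies within
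\[
O\big(K^{-2d}+k\lambda^{-1}L^{-d}+kL\big)=O(K^{-2d})
\]
of $\gamma((I-v_0)/L)$. Freeze $\zeta_0$, apply Theorem \ref{t:sq} with $\nu=K^{-2}$, and integrate in $\zeta_0$.
\end{proof}

\subsection{Weighted decoupling}
Fix dyadic numbers $\ell\ge\lambda^{-1}$ and $\mu\le|\Omega|$. In this subsection $J\subset V$ and $\omega\subset\Omega$ have lengths $\ell$ and $\mu$, and $f_\omega$ is defined by restricting $\hat f$ to $\eta\in\omega$. For $b\in\R^2$ let $f^b(v,y)=e^{ib_1v/\ell}f(v,y+b_2/\mu)$. Define
\[
g_J(z)=\lambda^{-3}+\sum_\omega\int_{\R^2}\frac{|T_J(f^b)_\omega(z)|^2}{(1+|b|^2)^2}\,db,\qquad G_\tau=\sum_{J\subset\tau}g_J.
\]

\begin{lem}\label{l:weights}
These weights have the following properties.
\begin{enumerate}
\item[(i)] $\sum_\omega|T_Jf_\omega|^2\lesssim g_J$.
\item[(ii)] If $z,z'\in Z$ and $D=h(z',\cdot)-h(z,\cdot)$, then
\[
g_J(z')\lesssim\Big(1+\sup_J\big(\mu|D|+\lambda\ell|D'|+\lambda\ell^2|D''|\big)\Big)^4g_J(z).
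\]
\item[(iii)] $\sum_{|\tau|=L}\|G_\tau\|_{L^u(\chi)}^u\lesssim\A(L)$ for every dyadic $L\ge\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $\Psi_z=\ell\mu\,\mathbf 1_{J\times\omega}\,e^{i\eta h(z,v)}\hat f(v,\eta)$ as a function of $(v/\ell,\eta/\mu)$. It is supported in a unit square, and its Fourier transform at $-b$ is $T_J(f^b)_\omega(z)$. So the integral in the definition of $g_J$ is a constant multiple of $\|\Psi_z\|_{H^{-2}}^2$. Pairing $\Psi_z$ with a bump function equal to $1$ on the square gives (i).

Next, $\Psi_{z'}=e^{i\eta D(v)}\Psi_z$. The $C^2$ norm of this multiplier on the square is bounded by a constant times the square of the large bracket in (ii). Extend the multiplier to $\R^2$ with comparable norm. Multiplication by a $C^2$ function is bounded on $H^2$, hence on $H^{-2}$, and (ii) follows.

In (iii) the terms $\lambda^{-3}$ contribute at most $\lambda^{-p}\le\lambda^{-d}$. Since $\|f^b\|=\|f\|$, Minkowski's inequality reduces the rest to the case $b=0$. Put $F=\sum_{J,\omega}\pm\mathbf 1_J(v)f_\omega$, with independent random signs. By Khintchine's inequality,
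\[
\sum_{|\tau|=L}\Big\|\sum_{J\subset\tau}\sum_\omega|T_Jf_\omega|^2\Big\|_{L^u(\chi)}^u\lesssim\mathbb E\sum_{|\tau|=L}\|T_\tau F\|_{L^p(\chi)}^p\le\A(L)\,\mathbb E\|F\|^p.
\]
Finally, $\|F\|_2=\|f\|_2$, and $\mathbb E\|F\|_p^p\lesssim\|(\sum_\omega|f_\omega|^2)^{1/2}\|_p^p\lesssim\|f\|_p^p$ by Rubio de Francia's inequality \cite{R} in the variable $y$.
\end{proof}

Let $L$ be admissible, and put
\begin{equation}\label{lstar}
\ell_*=K^{3d}\lambda^{-1}L^{1-d}.
\end{equation}
Then $\lambda^{-1}\le\ell_*\le L/K^2$. Suppose that $\ell_*\le\ell\le L/K^2$, and let $m_1,m_2$ be integers with
\begin{equation}\label{shifts}
R\le|m_1|<2R,\qquad|m_2|<2R,\qquad|m_2|\ge R\ \text{ unless }\ \mu\le\lambda\ell.
\end{equation}
Let $\mathcal P$ be any set of pairs $(J,\omega)$ such that $\omega+m_2\mu\subset\Omega$, and such that $J$ and $J+m_1\ell$ lie in a common dyadic interval of length $L/K^2$. For $|\tau|\ge L/K^2$ define
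\[
H_\tau=\sum_{(J,\omega)\in\mathcal P,\ J\subset\tau}T_Jf_\omega\ \overline{T_{J+m_1\ell}f_{\omega+m_2\mu}}.
\]
By Lemma \ref{l:weights}(i), $|H_\tau|\lesssim G_\tau$.

\begin{prop}\label{p:wdec}
With $\vartheta=u/r\in(1/2,1]$,
\[
\sum_{|\tau|=L}\|H_\tau\|_{L^u(\chi)}^u\lessapprox\A(L)^{1-\vartheta}\A(L/K)^\vartheta.
\]
\end{prop}

\begin{proof}
Let $\tau$ have length $L'=Lk^{-j}$ with $0\le j<N$, and let $\tau'$ run over its subintervals of length $L'/k$. We claim that
\begin{equation}\label{step}
\int|H_\tau|^rG_\tau^{1-r/2}\chi\,dz\lessapprox\sum_{\tau'}\int|H_{\tau'}|^rG_{\tau'}^{1-r/2}\chi\,dz+O(\lambda^{-\infty}).
\end{equation}
Assume this, and apply it $N$ times. Since $|H_\tau|\lesssim G_\tau$ and $r/2+1=u$, Lemma \ref{l:weights}(iii) gives
\[
\sum_{|\tau|=L}\int|H_\tau|^rG_\tau^{1-r/2}\chi\,dz\lessapprox\sum_{|\tau|=L/K}\int G_\tau^u\chi\,dz+O(\lambda^{-\infty})\lesssim\A(L/K).
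\]
We have the identity $|H_\tau|^u=(|H_\tau|^rG_\tau^{1-r/2})^\vartheta(G_\tau^u)^{1-\vartheta}$. So the proposition follows from H\"older's inequality and Lemma \ref{l:weights}(iii). It remains to prove \eqref{step}. We use the coordinates $\zeta$ attached to the left endpoint $v_0$ of $\tau$.

\smallskip
\emph{Frequency localization.} The function $H_{\tau'}$ is the integral of
\[
e^{i(\eta h(z,v)-\eta'h(z,v'))}\hat f(v,\eta)\overline{\hat f(v',\eta')}
\]
over a set on which $v,v'\in\tau'$, $v'-v=m_1\ell+O(\ell)$, and $\eta'-\eta=m_2\mu+O(\mu)$. Put
\[
c_0=m_2\mu,\quad c_1=\eta_0m_1\ell/L',\quad\Gamma=|c_0|+|c_1|,\quad\Upsilon=-(c_0\gamma+c_1\gamma')/\Gamma.
\]
By \eqref{shifts} and \eqref{lstar},
\begin{equation}\label{Gamma}
\Gamma\sim R(\mu+\lambda\ell/L'),\qquad\Gamma L'^d\gtrsim RK.
\end{equation}
We may assume that $\mathcal P$ is nonempty, and then $\Gamma\lesssim\lambda$. Let $s=(v-v_0)/L'$ and $s'=(v'-v_0)/L'$. Then $|s-s'|\le1/K\le1/R$, and $\eta'=\eta_0(1+O(1/R))$. Hence
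\begin{align*}
\eta\gamma(s)-\eta'\gamma(s')&=(\eta-\eta')\gamma(s)-\eta'(s'-s)\gamma'(s)+O(\lambda|s-s'|^2)\\
&=\Gamma\big(\Upsilon(s)+O(1/R)\big).
\end{align*}
By \eqref{taylor}, all $\zeta$-derivatives of $\eta\mathcal E(\zeta,v)-\eta'\mathcal E(\zeta,v')$ are
\[
O(R\mu L'^{d+1}+\lambda R\ell L'^d)=O(\Gamma L'^{d+1}).
\]
Apply $(*)$ with $\Lambda=1+\Gamma L'^{d+1}$, and pass to the variables $X_i=\Gamma L'^i\zeta_i$, $0\le i\le d$. By \eqref{Gamma}, $k\Lambda/(\Gamma L'^d)\lesssim1/R$. So, up to a negligible error, the function $\mathsf H_{\tau'}=\chi^{1/r}H_{\tau'}$ of $X$ has spectrum within $O(1/R)$ of $\Upsilon((\tau'-v_0)/L')$.

The vectors $\gamma',\dots,\gamma^{(d)}$ are independent and $(c_0,c_1)\ne0$, so $\Upsilon',\dots,\Upsilon^{(d-1)}$ are independent. The curves $\Upsilon$ form a compact family, and $r\le d(d-1)$. Thus Theorem \ref{t:dec} applies with $m=d-1$ and $\nu=1/k$. Let $B$ be a cube of side $R$ in the variables $X$, and multiply by a bump function adapted to $B$ with spectrum in $B(0,1/R)$. We obtain
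\begin{equation}\label{localdec}
\int_B|\mathsf H_\tau|^r\,dX\lessapprox\Big(\sum_{\tau'}\Big(\int|\mathsf H_{\tau'}|^rw_B\,dX\Big)^{2/r}\Big)^{r/2}+O(\lambda^{-\infty}),
\end{equation}
where $w_B=(1+\operatorname{dist}(X,B)/R)^{-2r-d-2}$.

\smallskip
\emph{The weights on these cubes.} Suppose that $z,z'\in Z$ and $|X-X'|\le\varrho R$. Then $|\zeta_i-\zeta_i'|\le\varrho R\Gamma^{-1}L'^{-i}$ and $|z-z'|\lesssim\varrho R\Gamma^{-1}L'^{-d}$. By \eqref{taylor}, the function $D=h(z',\cdot)-h(z,\cdot)$ satisfies
\[
|D^{(i)}|\lesssim\varrho R\Gamma^{-1}L'^{-i}\quad\text{on }\tau,\qquad i=0,1,2.
\]
Now \eqref{Gamma} and Lemma \ref{l:weights}(ii) give
\begin{equation}\label{const}
G_{\tau'}(X')\lesssim(1+|X-X'|/R)^4G_{\tau'}(X).
\end{equation}

\smallskip
\emph{Summation.} Tile by cubes $B$ of side $R$. In each cube that meets the image of $Z$, choose a point $X_B$ of that image. Since $G_\tau=\sum_{\tau'}G_{\tau'}$, H\"older's inequality bounds the main term of \eqref{localdec} by
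\[
G_\tau(X_B)^{r/2-1}\sum_{\tau'}G_{\tau'}(X_B)^{1-r/2}\int|\mathsf H_{\tau'}|^rw_B\,dX.
\]
Divide by $G_\tau(X_B)^{r/2-1}$ and use \eqref{const} on both sides. This gives
\[
\int_B|\mathsf H_\tau|^rG_\tau^{1-r/2}dX\lessapprox\sum_{\tau'}\int\frac{|\mathsf H_{\tau'}|^rG_{\tau'}^{1-r/2}\,dX}{(1+\operatorname{dist}(X,B)/R)^{d+2}}+O(\lambda^{-\infty}).
\]
The error is still negligible because $G_\tau\ge\lambda^{-3}$. Summing over the $\lambda^{O(1)}$ cubes and returning to the variable $z$ proves \eqref{step}.
\end{proof}

\section{Local smoothing estimates}\label{s:ls}

\subsection{The general case: proof of Theorem \ref{t:gen}}

\begin{prop}\label{p:main}
Let $d\ge1$ and suppose that $(\mathrm C_d)$ holds on the support of $a$. If the Fourier transform of $f$ is supported in $\{|\eta|\sim\lambda\}$, then
\[
\|Tf\|_{p_d}\lessapprox\lambda^{-d/p_d}\|f\|_{p_d}.
\]
\end{prop}

\begin{proof}
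The constants below depend only on the size of the domain, finitely many derivatives of $h$ and $a$, and a lower bound for the independence in $(\mathrm C_d)$. So we may localize, freeze $n-d-1$ of the variables $z_i$, and assume that $n=d+1$.

We argue by induction on $d$. For $d=1$, put $\eta=\lambda\varrho$. The phase $\varrho h(z,v)$ has nonsingular mixed Hessian in $z$ and $(\varrho,v)$. H\"ormander's $L^2$ estimate and Plancherel's theorem then give $\|Tf\|_2\lesssim\lambda^{-1/2}\|f\|_2$.

Let $d\ge2$, and adopt the setting of Section \ref{s:var}. Choose a Schwartz function $\psi$, with compactly supported Fourier transform, that does not vanish on the range of $h$. Replacing $f$ by $\psi(y)f$ and $a$ by $a/\psi(h)$, we may assume that $\|f\|_2\lesssim\|f\|_p$. Expanding $a$ in a Fourier series in $v$ reduces us to estimating $\|T_Vf\|_{L^p(\chi)}$. By conjugation we may assume that $\eta>0$. Split the spectrum into $O(K^{2d})$ intervals $\Omega$, and split $V$ into intervals of length $L_0=K^{-3d}$. It now suffices to prove
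\begin{equation}\label{goal}
\A(L_0)\lessapprox K^C\lambda^{-d}.
\end{equation}
Here and below $C$ depends only on $d$. Indeed, $K\sim\lambda^{1/N}$ and $N$ is arbitrary.

The induction hypothesis enters through the estimate
\begin{equation}\label{terminal}
\sum_{|\tau|=L}\Big\|\sum_{J\subset\tau,\ |J|=\ell}|T_Jf|^2\Big\|_{L^u(\chi)}^u\lessapprox\lambda^{1-d}(L\ell)^{d/2}\|f\|_p^p,\qquad\ell\le L.
\end{equation}
To prove it, let $P$ be a smooth projection to $|\eta|\sim\lambda$ with symbol $1$ on $\Omega$. Consider $f\mapsto(T_JPf)$ as a map from $L^q$ to $L^q(\chi;\ell^q_\tau\ell^2_J)$. For $q=\infty$ its norm is $O((L\ell)^{1/2})$. For $q=p_{d-1}\ge2$, we have
\[
\sum_\tau\Big(\sum_{J\subset\tau}|T_JPf|^2\Big)^{q/2}\lesssim\mathbb E\Big|T_VP\Big(\sum_J\pm\mathbf 1_Jf\Big)\Big|^q.
\]
Since $(\mathrm C_{d-1})$ holds, the norm is then $\lessapprox\lambda^{-(d-1)/q}$. As $p_d-p_{d-1}=d$, interpolation gives \eqref{terminal}. In particular, taking $\ell=L$,
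\begin{equation}\label{end}
\A(L)\lessapprox K^{4d}\lambda^{-d}\qquad\text{if }\lambda L^d<K^{4d}.
\end{equation}

Now let $L$ be admissible and $\|f\|\le1$. We expand the square function in Lemma \ref{l:sq} by a Whitney decomposition. For each $I$, select the maximal dyadic squares $J\times(J+m_1\ell)\subset I\times I$ of side $\ell\ge\ell_*$ with $|m_1|\ge R$. By maximality, $|m_1|<2R$. The rest of $I\times I$ consists of squares of side $\ell_*$ with $|m_1|<R$. This writes $|T_If|^2$ as a sum of products $T_Jf\,\overline{T_{J+m_1\ell}f}$.

The squares of side $\ell_*$ contribute at most $O(R)\sum_{J\subset\tau,\,|J|=\ell_*}|T_Jf|^2$. Since $L\ge\lambda^{-1/d}$, we have
\[
L\ell_*=K^{3d}\lambda^{-1}L^{2-d}\le K^{3d}\lambda^{-2/d}.
\]
By \eqref{terminal}, their total contribution to $\A(L)$ is $\lessapprox K^C\lambda^{-d}$.

For each $\ell>\ell_*$, decompose $\Omega\times\Omega$ in the same way into squares $\omega\times(\omega+m_2\mu)$, stopping at side $\min\{\lambda\ell,|\Omega|\}$. Then \eqref{shifts} holds. Grouping by $(\ell,\mu,m_1,m_2)$, we obtain $O(R^2\log^2\lambda)$ functions of the form $H_\tau$. Lemma \ref{l:sq} and Proposition \ref{p:wdec} therefore give
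\[
\A(L)\lessapprox R^p\A(L)^{1-\vartheta}\A(L/K)^\vartheta+K^C\lambda^{-d}.
\]
Since $\A(L)<\infty$ and $\vartheta>1/2$, it follows that
\[
\A(L)\lessapprox R^{2p}\A(L/K)+K^C\lambda^{-d}.
\]
Start from $L_0$ and iterate until \eqref{end} applies. This takes at most $N$ steps, and $R^{2pN}=K^{2pd}$. So \eqref{goal} holds.
\end{proof}

We now deduce the positive part of Theorem \ref{t:gen}. For a small $c>0$, the part of $P_\lambda f$ with $|\eta|\le c\lambda$ is negligible, by integration by parts in $v$. On the rest, Proposition \ref{p:main} applies with every $j\le d$ in place of $d$. We also have the trivial bounds $O(1)$ on $L^1=L^{p_0}$ and on $L^\infty$. Bernstein's inequality in $y$ gives the bound $O(\lambda)$ from $L^1$ to $L^\infty$.

The $j$-th expression in $\beta(d;p,q)$ is the affine function of $(1/p,1/q)$ that takes the values
\[
-1,\quad\frac{j-1}{p_{j-1}},\quad\frac j{p_j}\qquad\text{at}\qquad(1,0),\quad\Big(\frac1{p_{j-1}},\frac1{p_{j-1}}\Big),\quad\Big(\frac1{p_j},\frac1{p_j}\Big).
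\]
Likewise, $(d+1)/q-1/p$ takes the values $-1$, $d/p_d$, $0$ at $(1,0)$, $(1/p_d,1/p_d)$, $(0,0)$. These $d+1$ triangles cover the region $p\le q$. Interpolation gives
\[
\|TP_\lambda f\|_q\lessapprox\lambda^{-\beta(d;p,q)}\|f\|_p,
\]
and we sum in $\lambda$. Sharpness is shown in Section \ref{s:rem}.

\subsection{The two-parameter case: proof of \eqref{ls2}}
After an affine map taking the ellipse to the unit circle, translations and dilations produce the normal displacements spanned by the constants and the first harmonics. So $(\mathrm C_2)$ holds everywhere, and the preceding estimate gives smoothing of order $1/2$ for $2\le p\le4$. By interpolation with this and with the trivial $L^\infty$ bound, it suffices to prove
\begin{equation}\label{L8}
\|P_\lambda f*\sigma^0_{t,s}\|_{L^8(\mathbb D)}^8\lessapprox\lambda^{-3}\|f\|_8^8.
\end{equation}

Split $\sigma$ smoothly into four symmetric arcs. It is enough to treat the lower one, whose contribution is
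\[
\sqrt\kappa\int f(v,h(z,v))\,b(\kappa w^2)\,dv,\qquad w=v-x_1.
\]
Here $h$ is given by \eqref{hdef}, and $b$ is smooth and vanishes on $[3/4,\infty)$. As above, we may assume that $f$ has spectrum in $|\eta|\sim\lambda$. Insert a smooth dyadic partition of unity $\phi(w/\rho)$, with $\phi$ supported in $1/2\le|w|\le2$. The part $|w|\lesssim\lambda^{-1/2}$ has $L^8$ norm $O(\lambda^{-1/2}\|f\|_8)$, which is acceptable.

For $\rho\ge\lambda^{-1/2}$ let $\tilde f(v,y)=f(\rho v,\rho^2y)$. By \eqref{scale}, the corresponding part equals $\rho\sqrt\kappa\,\mathcal T\tilde f(\tilde z)$, where
\[
\mathcal Tg(z)=\int g(v,h(z,v))\,b(\kappa w^2)\phi(w)\,dv
\]
does not depend on $\rho$. The pair $(B,\tilde\kappa)$ stays in a fixed compact subset of $(0,\infty)\times[0,\infty)$. The operator $\mathcal T$ is local and translation invariant in $(x_1,A)$, and it satisfies $(\mathrm C_3)$ by Lemma \ref{l:axis}. Also, $\tilde f$ has spectrum in $|\eta|\sim\lambda\rho^2$. Apply Proposition \ref{p:main} with $d=3$, $p_3=7$, and interpolate with $L^\infty$. Localizing $\tilde f$ to unit squares by band-limited bump functions and summing, we get
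\[
\int|\mathcal T\tilde f|^8\,d\tilde z\lessapprox(\lambda\rho^2)^{-3}\|\tilde f\|_8^8=(\lambda\rho^2)^{-3}\rho^{-3}\|f\|_8^8.
\]
Finally, $dx\,dt\,ds\sim dz=\rho\,d\tilde z$. So this part contributes
\[
\lessapprox\rho^8\cdot\rho\cdot(\lambda\rho^2)^{-3}\rho^{-3}\|f\|_8^8=\lambda^{-3}\|f\|_8^8.
\]
Summing over the $O(\log\lambda)$ values of $\rho$ proves \eqref{L8}.

\subsection{The three-parameter case: proof of \eqref{ls3}}
The map $(t,s,\theta)\mapsto\bS$ is four-to-one off $t=s$, and its Jacobian is a constant multiple of $|t-s|$. So the left side of \eqref{ls3} is bounded by the $L^p(dx\,d\bS)$ norm of the average, taken over a compact set of ellipses. Up to rotations, the average is a finite sum of operators $T$, and these satisfy $(\mathrm C_4)$ by Lemma \ref{l:ell}. Since $\beta(4;p,p)=\beta_3(p)$ for $p\ge2$, Theorem \ref{t:gen} gives \eqref{ls3}.

\subsection{Remarks on the estimates}\label{s:rem}

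$(i)$ \emph{Sharpness.} We use Knapp-type examples, as in \cite{LLO,Z}. Let $n=d+1$ and $a(z_0,v_0)\ne0$. Take $\hat\psi\in C_c^\infty((1,2))$ with $\psi(0)=1$, and a bump function $\phi\ge0$ with small support about $0$. For $\lambda^{-1}\le\rho\le1$, the function
\[
f(v,y)=\phi\big((v-v_0)/\rho\big)\,\psi\big(\lambda(y-h(z_0,v))\big)
\]
satisfies $\|f\|_{L^p_{-\beta}}\lesssim\lambda^{-\beta}(\rho/\lambda)^{1/p}$. Let $\rho=\lambda^{-1/j}$ with $1\le j\le d$, or let $\rho=1$. By \eqref{taylor}, $|Tf(z)|\gtrsim\rho$ whenever
\[
|\zeta_i(z)-\zeta_i(z_0)|\le c\min\{1,\lambda^{-1}\rho^{-i}\},\qquad0\le i\le d.
\]
This set has measure $\sim\lambda^{-(j+1)/2}$ in the first case and $\sim\lambda^{-d-1}$ in the second. Hence $\beta\le\beta(d;p,q)$ is necessary in Theorem \ref{t:gen}.

The same functions apply to ellipses, since the rest of the ellipse contributes $O(\lambda^{-\infty})$. Choosing $z_0$ with $t\neq s$ gives $\beta\le\beta_3(p)$ in \eqref{ls3}. A point which is not a vertex gives $\beta\le\min\{1/2,3/p\}$ in \eqref{ls2}. At a vertex, take $\rho=\lambda^{-1/4}$, and vary $A,x_1,B,\kappa$ in \eqref{hdef} by at most $c\rho^4,c\rho^3,c\rho^2,c$, respectively. The average is $\gtrsim\rho$ on this set, which has measure $\sim\rho^9$. So $\beta\le1/4+1/p$ in \eqref{ls2}. This completes the proofs of Theorems \ref{t:ls} and \ref{t:gen}.

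\smallskip
$(ii)$ \emph{Half-wave operators.} The estimates in \cite{LLO} concern
\[
\mathcal U^\theta_\pm f(x,t,s)=a(x,t,s)\int e^{i(x\cdot\xi\pm|\bS\xi|)}\hat f(\xi)\,d\xi,\qquad f\in L^p_\alpha.
\]
Localize $\xi$ to a narrow sector with $|\xi|\sim\lambda$, and localize $\bS$ to a small set. By stationary phase, one of the arc averages treated above has multiplier
\[
\lambda^{-1/2}e^{\pm i|\bS\xi|}\,b_\lambda(\bS,\xi/\lambda),
\]
where $b_\lambda$ and $1/b_\lambda$ have bounded derivatives. Expand $1/b_\lambda$ in a Fourier series in $\xi/\lambda$. This writes $\lambda^{-1/2}\mathcal U^\theta_\pm f$ as a rapidly convergent combination of arc averages of translates of $f$. Hence the estimates of \cite[Theorem 1.3]{LLO} hold for all $2\le p<\infty$ when $\alpha>1/2-\beta_2(p)$ and $\alpha>1/2-\beta_3(p)$, respectively. These thresholds are sharp, by $(i)$ and the asymptotic expansion of $\hat\sigma$.

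\smallskip
$(iii)$ In \cite[Section 2.3]{LLO} the condition $\alpha\ge1/4-1/p$ is stated to be necessary for both estimates. For two parameters this agrees with Theorem \ref{t:ls}. For three parameters, the example given there confines $\theta$ to a set of measure $\sim\lambda^{-1/4}$ when $t\ne s$. It therefore yields only $\alpha\ge1/4-5/(4p)$, which is one of the conditions in $(i)$.

\end{document}
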